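\documentclass[oneside,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\sk}[1]{\langle #1\rangle}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pv}{p.v.}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Critical knots do not bubble\\ \Large Sharp a priori estimates for stationary points\\ of the M\"obius energy}
\author{Claude}
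\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the regularity of a stationary point of O'Hara's M\"obius energy is controlled by its energy $E$ alone. After a M\"obius transformation it has length one and extends holomorphically to a strip of width $e^{-CE}$, and in any position its total curvature is at most $CE$. The constant is absolute, neither minimality nor smallness is assumed, and both rates are optimal. Consequently, stationary knots of bounded energy form a compact set modulo M\"obius transformations, and there are only finitely many critical values below any level. The main step is a Harnack inequality for the energy density in which the total energy does not appear.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\G\subset\R^n$, $n\ge2$, be a closed curve with arc-length parametrization $\g:\R/L\Z\to\R^n$. Its \emph{M\"obius energy}, defined by Jun O'Hara in \cite{OH}, is
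\[
 E=E(\G)=\int_0^L\int_{-L/2}^{L/2}\left(\frac1{|\g(s+w)-\g(s)|^2}-\frac1{w^2}\right)dw\,ds .
\]
By a \emph{stationary knot} we mean a curve of finite energy whose first variation $\delta E(\g;h)$ vanishes for all smooth $h$.

Michael Freedman, Zheng-Xu He, and Zhenghan Wang \cite{FHW} discovered the M\"obius invariance of $E$, minimized it in prime knot classes, and showed that local minimizers are $C^{1,1}$. He \cite{He} improved this to $C^\infty$. Simon Blatt, Philipp Reiter, and Armin Schikorra \cite{BRS} proved that every stationary knot is smooth, and Blatt and Nicole Vorderobermeier \cite{BV} that it is analytic. There are related results for other energies of O'Hara's family \cite{BRS2,Vo}.

These theorems are qualitative: their bounds depend on the individual curve. The $\eps$-regularity theorem of \cite{Bl20} gives uniform bounds on a scale where the energy does not concentrate, but it does not say how small that scale is. For general curves of bounded energy it can be arbitrarily small in every M\"obius image, since one summand of a composite knot can be pulled tight. Rob Kusner and John Sullivan \cite{KS} conjectured that minimizing sequences in composite classes do just this. The closest compactness result known to us, due to Chuanhuan Li and Ronggang Li \cite{LL}, concerns the cross energy of two-component links near its minimum.

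In this article we show that stationarity excludes such degeneration at every energy level, and we determine how the resulting estimates depend on the energy. A constant is called \emph{absolute} if it depends on nothing, not even on $n$.

\begin{theorem}[A priori estimates]\label{thm:main}
There is an absolute constant $C$ such that every stationary knot $\G\subset\R^n$ of energy $E$ has the following properties.
\begin{enumerate}
\item[(i)] The total curvature of $\G$ is at most $CE$.
\item[(ii)] Some M\"obius image of $\G$ has length one, and its arc-length parametrization $\g$ extends holomorphically to $\{|\Im z|<e^{-CE}\}$ with $|\g'|\le2$. In particular,
\[
 \|\g^{(k+1)}\|_{L^\infty}\le 2\,k!\,e^{CEk}\qquad\text{for all }k\ge0.
\]
Moreover, $|\g(s+w)-\g(s)|\ge e^{-CE}|w|$ for $|w|\le\frac12$.
\end{enumerate}
\end{theorem}

Neither the linear nor the exponential rate can be improved.

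\begin{theorem}[Optimality]\label{thm:sharp}
There are $c>0$ and stationary knots $\G_m\subset\R^3$ with $E(\G_m)\to\infty$ such that $\G_m$ has total curvature at least $cE(\G_m)$, and every M\"obius image of $\G_m$ of length one has curvature at least $e^{cE(\G_m)}$ at some point.
\end{theorem}

\begin{theorem}[Compactness and discreteness]\label{thm:compact}
Let $\Lambda<\infty$.
\begin{enumerate}
\item[(i)] Every sequence of stationary knots in $\R^n$ with $E\le\Lambda$ has a subsequence which, after M\"obius transformations, converges smoothly to a stationary knot.
\item[(ii)] Only finitely many numbers in $[0,\Lambda]$ are energies of stationary knots, even if all dimensions $n$ are taken together.
\end{enumerate}
\end{theorem}

Behind Theorem~\ref{thm:main} lies a local statement which is independent of the energy. For $b=\g(s)$ define the \emph{energy density}
\[
 V(b)=V_\G(b):=\int_{-L/2}^{L/2}\left(\frac1{|\g(s+w)-b|^2}-\frac1{w^2}\right)dw-\frac4L,
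 \qquad\text{so that}\quad\int_\G V\,ds=E-4 .
\]
Unless $\G$ is a round circle, $V\,ds$ is a positive M\"obius invariant measure. We show that on a stationary knot every arc of a fixed absolute mass is uniformly analytic after a M\"obius transformation, however complicated the rest of the knot may be. This is the combination of two independent steps.

\begin{theorem}[Harnack inequality]\label{thm:harnack}
There is an absolute constant $\delta\in(0,\frac12)$ with the following property. If $\G$ is a stationary knot other than a round circle and $b\in\G$, then there is a M\"obius transformation $T$ such that $T(\G)\subset\R^n$ has diameter at least $\delta$ and length at most $5$, and
\[
 \tfrac12\le V_{T(\G)}\le2
\]
at all points within intrinsic distance $\delta$ of $T(b)$.
\end{theorem}

\begin{theorem}[Analytic continuation]\label{thm:analytic}
There is an absolute constant $c>0$ with the following property. Let $\g$ be a stationary knot parametrized by arc length, and let $r>0$ satisfy
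\begin{equation}\label{eq:hyp}
 \diam\G\ge r,\qquad V(\g(s))\le 1/r\quad\text{for }|s|\le r.
\end{equation}
Then $\g$ extends holomorphically to $\{|z|<cr\}$ with $|\g'|\le2$.
\end{theorem}

Theorem~\ref{thm:harnack} is the heart of the matter. It is proven in Section~\ref{sec:harnack}, from a conservation law derived in Section~\ref{sec:law}. We send a point of the knot to infinity and obtain a curve asymptotic to a line. Two knotted pieces on this curve at distance $R$ contribute a positive term of order $R^{-1}$ to the conserved quantity, while at most points everything that could balance it is $O(R^{-7/6})$. So there can be only one such piece. Theorem~\ref{thm:analytic} is proven in Section~\ref{sec:analytic}, Theorems~\ref{thm:main} and~\ref{thm:compact} in Section~\ref{sec:global}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

Several ideas come from earlier work. Inversion in a point of the knot goes back to \cite{FHW}, and the description of $V$ as an excess of length to Peter Doyle and Oded Schramm, see \cite{KS}. Pohozaev identities are a standard tool for necks in conformally invariant problems; a nonlocal one is due to Francesca Da Lio, Paul Laurain, and Tristan Rivi\`ere \cite{DLR}. Dorian Martino and Yilin Wang \cite{MW} derive balancing laws from M\"obius invariance for constrained planar minimizers of $E$. Continuing a solution by means of a complex ordinary differential equation is in the spirit of Hans Lewy \cite{Le}. Our examples rest on symmetric criticality \cite{Pa}, which was applied to $E$ in \cite{KK,BGRM}.

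Let us finally point out two limitations. We use the qualitative regularity of \cite{BRS,BV} and do not reprove it. Furthermore, our results do not decide the conjecture of Kusner and Sullivan, since a minimizing sequence need not consist of stationary knots.

\section{A conservation law}\label{sec:law}

From now on $c$ and $C$ denote positive absolute constants which may change from line to line, and $A\lesssim B$ means $A\le CB$. Balls without a specified center are centered at the origin.

\subsection{Known facts}

We will use the following results.
\begin{enumerate}
\item[(F1)] An arc-length parametrized closed curve has finite energy if and only if it is injective and of class $H^{3/2}$ \cite{Bl12a}. Its bi-Lipschitz constant is bounded in terms of $E$ \cite{OH,FHW}, and $E$ is M\"obius invariant \cite{FHW}.

\item[(F2)] The injective curves with $|\g'|$ bounded away from zero form an open subset of $H^{3/2}\cap H^{1,\infty}$, on which $E$ is $C^1$ \cite[Theorem~1, Lemma~2.1]{BRS}. If $|\g'|=1$, then $\delta E(\g;h)=\pv\iint K_h\,ds\,dt$, where
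\[
 K_h(s,t)=\frac1{|\Delta\g|^2}\left(\sk{\g'(s),h'(s)}+\sk{\g'(t),h'(t)}-2\frac{\sk{\Delta\g,\Delta h}}{|\Delta\g|^2}\right)
\]
and $\Delta f=f(t)-f(s)$.

\item[(F3)] A stationary knot is analytic in arc length \cite{BRS,BV}. By \cite[Section~6]{FHW} it satisfies, for all $s$,
\begin{equation}\label{eq:EL}
 \pv\int_{\R/L\Z}\left(2\,\frac{\Delta\g-\sk{\Delta\g,\g'(s)}\g'(s)}{|\Delta\g|^2}-\g''(s)\right)\frac{dt}{|\Delta\g|^2}=0 .
\end{equation}

\item[(F4)] If $\g$ is a stationary knot, there are $\theta\in(0,1)$ and $C_\g<\infty$ such that $|E(\eta)-E(\g)|^{\theta}\le C_\g\|\nabla E(\eta)\|_{L^2}$ for all smooth $\eta$ in an $H^3$-neighborhood of $\g$, where $\nabla E$ is the $L^2$-gradient. This is the \L ojasiewicz--Simon inequality of \cite{Bl12b}. It is needed only for Theorem~\ref{thm:compact}(ii).
\end{enumerate}

\subsection{Inversion in a point of the knot}

Let $\G$ be a smooth embedded closed curve, $b=\g(0)$, and $\iota_b(y):=(y-b)/|y-b|^2$. By Taylor's formula,
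\begin{equation}\label{eq:taylor}
 \iota_b(\g(t))=\frac{\g'(0)}t+\frac{\g''(0)}2+t\,g(t)
\end{equation}
with $g$ smooth near $0$. Put $\ee:=-\g'(0)$. Let $\beta:\R\to\R^n$ be an arc-length parametrization of $\iota_b(\G\setminus\{b\})-\g''(0)/2$, with the orientation of $\g$, and write
\[
 \beta=x\,\ee+u,\qquad u\perp\ee .
\]
We call $\beta$ the \emph{long knot} at $b$. By \eqref{eq:taylor} it is bi-Lipschitz and, with constants depending on the curve,
\begin{equation}\label{eq:asym}
 u=O(|s|^{-1}),\quad\beta'=\ee+O(|s|^{-2}),\quad\beta''=O(|s|^{-3}),\quad\beta'''=O(|s|^{-4})\qquad\text{as }|s|\to\infty.
\end{equation}
The nonnegative measure $d\mu:=(1-x')\,ds$ satisfies
\begin{equation}\label{eq:mu}
 t-s=x(t)-x(s)+\mu([s,t])\quad\text{for }s<t,\qquad |u'|^2\le2(1-x'),
\end{equation}
and \eqref{eq:taylor} gives
\[
 \mu(\R)=\lim_{\eps\searrow0}\left(\int_{\eps<|t|<L/2}\frac{dt}{|\g(t)-b|^2}-\frac2\eps\right)=V(b).
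\]
Hence $V(b)>0$ unless $\G$ is a round circle. For an arc $A\subset\G\setminus\{b\}$ with end points $y',y''$ let
\[
 \ell_b(A):=\int_A\frac{ds}{|y-b|^2},\qquad \ex_b(A):=\ell_b(A)-\frac{|y'-y''|}{|y'-b|\,|y''-b|}.
\]
So $\ell_b(A)$ is the length of $\iota_b(A)$, and $\ex_b(A)$ is the excess of this length over the chord. By \eqref{eq:mu}, $\ex_b(A)$ is at most the $\mu$-measure of the corresponding parameter interval. Therefore
\begin{equation}\label{eq:super}
 V(b)=\sup_A\ex_b(A),\qquad \ex_b(A)+\ex_b(A')\le V(b)\quad\text{if }A\cap A'=\emptyset .
\end{equation}
If $T$ is a M\"obius transformation with $\infty\notin T(\G)$ and conformal factor $|DT|$, then $\iota_{T(b)}\circ T\circ\iota_b^{-1}$ is a similarity of ratio $1/|DT(b)|$. Thus
\begin{equation}\label{eq:covariance}
 V_{T(\G)}(T(b))=V_\G(b)/|DT(b)| ,
\end{equation}
which is the invariance of $V\,ds$.

\subsection{Testing with special conformal fields}

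Let $h$ be $C^1$ and piecewise smooth. The bracket in $K_h$ is symmetric and vanishes on the diagonal. It is thus $O(|t-s|^2)$, unless a break point of $h$ lies between $s$ and $t$, in which case it is $O(|t-s|)$. So $K_h$ is integrable, and for a stationary knot (F2) and mollification give $\iint K_h=0$.

Now $K_h\,ds\,dt$ is the variation in direction $h$ of $|\g'(s)||\g'(t)||\Delta\g|^{-2}ds\,dt$, which is invariant under M\"obius transformations and reparametrizations. Hence M\"obius images of stationary knots are stationary. Likewise, the long knots of a stationary knot satisfy
\begin{equation}\label{eq:weak}
 \iint_{\R^2}K_h\,ds\,dt=0\qquad\text{for all compactly supported, piecewise smooth }h\in C^1,
\end{equation}
where $K_h$ is now formed with $\beta$.

For $|a|<R$ put
\[
 S_R(a):=\int_{-R}^a\int_a^R\frac{|Y|^2X+|X|^2Y}{|X+Y|^4}\,dt\,ds,\qquad X:=\beta(t)-\beta(a),\quad Y:=\beta(a)-\beta(s).
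\]

\begin{lemma}[Conservation law]\label{lem:law}
If $\beta$ is a long knot of a stationary knot, then $S_R(a)-S_R(a')\to0$ as $R\to\infty$ for all $a,a'\in\R$.
\end{lemma}

\begin{proof}
Fix $v\in\R^n$ and let $Z(\xi):=2\sk{v,\xi}\xi-|\xi|^2v$. Then
\[
 \sk{Z(\xi)-Z(\eta),\xi-\eta}=\sk{v,\xi+\eta}\,|\xi-\eta|^2 .
\]
Let $h_a(t):=Z(\beta(t)-\beta(a))$ for $t>a$ and $h_a(t):=0$ for $t\le a$. This field is $C^1$ and piecewise smooth, and $\sk{\beta',h_a'}=2\sk{v,\beta-\beta(a)}$ on $(a,\infty)$. So $K_{h_a}(s,t)=0$ if $s$ and $t$ lie on the same side of $a$. For $s<a<t$ we find
\[
 K_{h_a}=\frac{2\sk{v,X}|X+Y|^2-2\sk{Z(X),X+Y}}{|X+Y|^4}=2\,\frac{\sk{v,\,|Y|^2X+|X|^2Y}}{|X+Y|^4}.
\]
Hence $\iint_{[-R,R]^2}K_{h_a}=4\sk{v,S_R(a)}$.

The difference $h:=h_a-h_{a'}$ vanishes near $-\infty$, and near $+\infty$ it equals $B\beta+v_0$ for a constant matrix $B$ and a constant vector $v_0$. Choose $\chi\in C_0^\infty((-2,2))$ with $\chi=1$ near $[-1,1]$ and test \eqref{eq:weak} with $\chi(\cdot/R)h$. After rescaling this yields
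\[
 4\sk{v,S_R(a)-S_R(a')}=-\iint_{\R^2\setminus[-1,1]^2}K^R\,ds\,dt ,
\]
where $K^R$ is the kernel formed with the curve $\beta(R\,\cdot)/R$ and the field $\chi\,h(R\,\cdot)/R$. By \eqref{eq:asym}, these converge in $C^3_{\rm loc}(\R\setminus\{0\})$ to $s\ee$ and to $f(s)B\ee$, where $f(s):=\chi(s)\max(s,0)$. The curves are uniformly bi-Lipschitz and the fields uniformly Lipschitz. Outside $[-1,1]^2$ the kernels $K^R$ are therefore dominated by a multiple of $\min(1,|t-s|^{-2})$, and they vanish unless $\min(|s|,|t|)\le2$. Their limit is
\[
 \sk{B\ee,\ee}\,\partial_s\partial_tF,\qquad F(s,t):=\frac{f(t)-f(s)}{t-s}.
\]
Integrate $\partial_s\partial_tF$ over $[-\rho,\rho]^2\setminus[-1,1]^2$ for $\rho>2$. The outer corners contribute nothing, and the inner ones give
\[
 -F(1,1)-F(-1,-1)+2F(-1,1)=-1-0+1=0 .\qedhere
\]
\end{proof}

\section{Harnack inequality: Proof of Theorem~\ref{thm:harnack}}\label{sec:harnack}

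Let $\beta=x\ee+u$ be a long knot of a non-round stationary knot, scaled so that $\mu(\R)=1$. With suprema taken over the compact intervals $I$ containing $a$, we set
\[
 M(a):=\sup_I\frac{\mu(I)}{|I|},\qquad N(a):=\sup_I\left(\frac1{|I|}\int_I|u|^{4/3}\right)^{3/4},\qquad G:=\{M\le\tfrac12\}.
\]
The maximal theorem gives
\begin{equation}\label{eq:max}
 |\{M>\lambda\}|\le2/\lambda,\qquad \|N\|_{L^{3/2}}\lesssim\|u\|_{L^{3/2}} .
\end{equation}
By \eqref{eq:asym}, $N$ is bounded, $M(a)\to0$ as $a\to\infty$, and $u\in H^1\cap L^{3/2}$. We denote the Hilbert transform by
\[
 Hu(a)=\frac1\pi\int_0^\infty\frac{u(a-q)-u(a+q)}q\,dq .
\]
Its norm on $L^{3/2}(\R,\R^n)$ does not depend on $n$, by the Marcinkiewicz--Zygmund theorem; see \cite{Gr} for these standard facts.

\subsection{The two components of the conservation law}

\begin{lemma}[Pointwise estimates]\label{lem:pointwise}
For every $a\in G$ we have
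\begin{align}
 |Hu(a)|&\lesssim M(a)^{3/4}N(a)^{1/2},\label{eq:normal}\\
 \iint_{s<a<t}\frac{(a-s)(t-a)}{(t-s)^3}\,d\mu(s)\,d\mu(t)&\lesssim M(a)^{1/2}N(a).\label{eq:parallel}
\end{align}
\end{lemma}

\begin{proof}
Abbreviate $M=M(a)$ and $N=N(a)$. Write $s=a-p$, $t=a+q$, $w=p+q$, and
\[
 X=\tilde q\,\ee+u_+,\qquad Y=\tilde p\,\ee+u_- ,
\]
where $u_+=u(t)-u(a)$ and $u_-=u(a)-u(s)$. By \eqref{eq:mu} we have $\tilde q=q-\mu([a,t])\ge q/2$ and $\tilde p=p-\mu([s,a])\ge p/2$. Moreover,
\begin{equation}\label{eq:sizes}
 \tilde q\le|X|\le q,\qquad\tilde p\le|Y|\le p,\qquad\tilde p+\tilde q\le|X+Y|\le w,
\end{equation}
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:lip}
 |u(a+r)-u(a)|\le\sqrt{2M}\,|r|\qquad\text{for all }r\in\R.
\end{equation}

\emph{The normal component.} Since $\mu([s,t])/w\le\min(M,1/w)$, it follows from \eqref{eq:sizes} that the part of the integrand of $S_R(a)$ orthogonal to $\ee$ is
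\[
 \frac{p^2u_++q^2u_-}{w^4}+O\left(\min\Big(M,\frac1w\Big)\frac{|u_+|+|u_-|}{w^2}\right).
\]
By \eqref{eq:lip}, the mean of $|u(a\pm r)-u(a)|$ over $r\in[2^j,2^{j+1}]$ is
$\lesssim\min(2^jM^{1/2},N)\le(2^jM^{1/2}N)^{1/2}$. Thus the integral of the error term over $p,q>0$ is bounded by a multiple of
\[
 \int_\R\min\Big(M,\frac1{|r|}\Big)\frac{|u(a+r)-u(a)|}{|r|}\,dr
 \lesssim\sum_{j\in\Z}\min(M,2^{-j})\,2^{j/2}M^{1/4}N^{1/2}\lesssim M^{3/4}N^{1/2}.
\]
As $u$ is bounded, we may replace the domain $[0,R+a]\times[0,R-a]$ of the main term by $[0,R]^2$ at the cost of $o(1)$. Exchanging $p$ and $q$ in its second summand and using $\int_0^\infty p^2w^{-4}dp=1/(3q)$, we obtain
\[
 \int_0^R\int_0^R\frac{p^2\big(u(a+q)-u(a-q)\big)}{w^4}\,dp\,dq\longrightarrow-\frac\pi3Hu(a).
\]
So Lemma~\ref{lem:law} gives
\[
 |Hu(a)-Hu(a')|\lesssim(M^{3/4}N^{1/2})(a)+(M^{3/4}N^{1/2})(a')\qquad\text{for }a,a'\in G .
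\]
Let $a'\to\infty$. Then $M(a')\to0$, and $Hu(a')\to0$ because $Hu\in H^1$. This proves \eqref{eq:normal}.

\emph{The parallel component.} Let $k(p,q):=pq/(p+q)^3$. The $\ee$-component of the integrand is
\[
 \frac{(\tilde p^2+|u_-|^2)\tilde q+(\tilde q^2+|u_+|^2)\tilde p}{\big((\tilde p+\tilde q)^2+|u_++u_-|^2\big)^2}
 =k(\tilde p,\tilde q)+O\left(\frac{|u_+|^2+|u_-|^2}{w^3}\right).
\]
By \eqref{eq:lip}, for any $\rho>0$ the integral of the error term is bounded by a multiple of
\begin{align*}
 \int_\R\frac{|u(a+r)-u(a)|^2}{r^2}\,dr
 &\lesssim\rho M+M^{1/3}\int_{|r|>\rho}\frac{|u(a+r)-u(a)|^{4/3}}{|r|^{4/3}}\,dr\\
 &\lesssim\rho M+M^{1/3}N^{4/3}\rho^{-1/3}.
\end{align*}
For $\rho=NM^{-1/2}$ this is $\lesssim M^{1/2}N$.

In the main term we split $ds=x'(s)\,ds+d\mu(s)$, and likewise $dt$. Put $P:=x(a)-x(-R)$ and $Q:=x(R)-x(a)$. Since $\tilde p,\tilde q>0$, the fundamental theorem of calculus gives
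\[
 \int_a^Rk(\tilde p,\tilde q)\,x'(t)\,dt=\frac{Q^2}{2(\tilde p+Q)^2},
\]
whether or not $x$ is monotone, and similarly in the variable $s$. Hence the two mixed terms together tend to $\mu(\R)/2=1/2$. As $P-Q$ stays bounded, the term without $\mu$ equals
\[
 \frac{PQ}{2(P+Q)}=\frac{P+Q}8-\frac{(P-Q)^2}{8(P+Q)}=\frac{x(R)-x(-R)}8+o(1).
\]
The last term increases to
\[
 \Phi(a):=\iint_{s<a<t}k(\tilde p,\tilde q)\,d\mu(s)\,d\mu(t).
\]
We have $\frac14k(p,q)\le k(\tilde p,\tilde q)\le8p/(p+q)^2$. The function $q\mapsto p/(p+q)^2$ is decreasing with integral one, so $\Phi(a)\le8M(a)$. Altogether,
\[
 \sk{S_R(a),\ee}=\frac{x(R)-x(-R)}8+\frac12+\Phi(a)+O(M^{1/2}N)+o(1).
\]
The first two terms do not depend on $a$. Applying Lemma~\ref{lem:law} and letting $a'\to\infty$ as before, we get $\Phi(a)\lesssim M^{1/2}N$. This implies \eqref{eq:parallel}.
\end{proof}

\subsection{Estimate of the normal part}

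\begin{lemma}[Distance from the asymptote]\label{lem:u}
We have $\|u\|_{L^{3/2}}+\|u\|_{L^\infty}\lesssim1$.
\end{lemma}

\begin{proof}
The weak bound in \eqref{eq:max} shows that $\int_GM^{9/4}\lesssim1$. So by \eqref{eq:normal},
\[
 \int_G|Hu|^{3/2}\lesssim\Big(\int_GM^{9/4}\Big)^{1/2}\Big(\int_\R N^{3/2}\Big)^{1/2}\lesssim\|u\|_{L^{3/2}}^{3/4}.
\]
Since $|\R\setminus G|\le4$, every interval of length $5$ meets $G$ in measure at least one. Also $\|(Hu)'\|_{L^2}=\|u'\|_{L^2}\le\sqrt2$ by \eqref{eq:mu}. Hence $\|Hu\|_{L^\infty}\le\|Hu\|_{L^{3/2}(G)}+\sqrt{10}$, which controls $Hu$ on $\R\setminus G$. Using $u=-H(Hu)$, we arrive at
\[
 \|u\|_{L^{3/2}}\lesssim\|Hu\|_{L^{3/2}}\lesssim1+\|u\|_{L^{3/2}}^{1/2}.
\]
The left-hand side is finite, so it is $\lesssim1$. The $L^\infty$ bound follows from this and $\|u'\|_{L^2}\le\sqrt2$.
\end{proof}

\subsection{Concentration of the excess}

\begin{proposition}[There is only one knotted piece]\label{prop:conc}
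There is an absolute constant $C_0$ such that for every non-round stationary knot $\G$ and every $b\in\G$ there is an arc $A_b\subset\G\setminus\{b\}$ with
\[
 \ell_b(A_b)\le C_0V(b),\qquad \ex_b(A_b)\ge\tfrac9{10}V(b).
\]
\end{proposition}

\begin{proof}
By scaling we may assume $V(b)=1$. Let $R\ge16$, and cut an interval of length $5R$ into consecutive intervals $I_1,\dots,I_5$ of length $R$. By \eqref{eq:max}, Lemma~\ref{lem:u}, and Chebyshev's inequality, there is a point $a\in I_3$ with
\[
 M(a)\le8/R,\qquad N(a)\lesssim R^{-2/3}.
\]
In particular $a\in G$. The kernel in \eqref{eq:parallel} is at least $1/(125R)$ on $I_1\times I_5$, so
\[
 \mu(I_1)\,\mu(I_5)\lesssim R\cdot R^{-1/2}\cdot R^{-2/3}=R^{-1/6}.
\]
Thus one of the two outer intervals has mass $\lesssim R^{-1/12}$. Removing it, we see that $f(\ell):=\sup_{|I|=\ell}\mu(I)$ satisfies
\[
 f(4R)\ge f(5R)-CR^{-1/12}.
\]
Since $f(\ell)\to1$ as $\ell\to\infty$, summing a geometric series gives $f(\ell)\ge1-C\ell^{-1/12}$ for $\ell\ge64$.

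For a large absolute constant $C_0$ we therefore find an interval $I$ of length $C_0$ with $\mu(I)\ge0.95$. Along $I$ the function $x$ increases by $C_0-\mu(I)\ge C_0-1$. By Lemma~\ref{lem:u}, the chord of $\beta(I)$ is then at most $C_0-0.95+C/(C_0-1)$. This is at most $C_0-0.9$ if $C_0$ is large enough.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:harnack}}

Let $\beta$ be the long knot at $b$, scaled so that $\mu(\R)=1$, and let $I$ be the interval just found. By Lemma~\ref{lem:u} there are an absolute constant $C_1\ge C_0$ and a point $q\in\R^n$ with
\[
 \dist(q,\beta(\R))\ge1,\qquad\beta(I)\subset B_{C_1}(q).
\]
Let $T$ be the M\"obius transformation which first maps $\G$ to $\beta$ and then applies $\iota_q$. We replace $\G$ by $T(\G)$. Then $T(b)=0$, $V(0)=1$, and $\G\subset\overline B_1$, so $\G$ has length at most $5$ by Lemma~\ref{lem:length}. The arc $A_0:=\iota_q(\beta(I))$ lies outside $B_{1/C_1}$ and satisfies
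\[
 \ell_0(A_0)\le C_1,\qquad\ex_0(A_0)\ge0.9 .
\]
In particular, $\diam\G\ge1/C_1$.

Let $\delta<1/(16C_1)$ and $p\in\G\cap\overline B_\delta$. On an arc $A$ outside $B_{1/(8C_1)}$ we have $|y-p|/|y|=1+O(C_1\delta)$, and hence
\[
 |\ex_p(A)-\ex_0(A)|\lesssim C_1\delta\min(\ell_0(A),\ell_p(A)).
\]
Fix $\delta$ so small that the left-hand side is at most $0.1$ whenever this minimum is at most $2C_1$. Then
\[
 V(p)\ge\ex_p(A_0)\ge0.8 .
\]

Now suppose that $V(p)\le2$, and let $A_p$ be the arc from Proposition~\ref{prop:conc}. It meets $A_0$, for otherwise \eqref{eq:super} would give $V(p)\ge0.9V(p)+0.8$, that is, $V(p)\ge8$. Since $\iota_p(A_0)\subset\overline B_{2C_1}$ and $\iota_p(A_p)$ has length at most $2C_1$, we get $\iota_p(A_p)\subset\overline B_{4C_1}$. So $A_p$ lies outside $B_{1/(8C_1)}$, and
\[
 0.9\,V(p)\le\ex_p(A_p)\le\ex_0(A_p)+0.1\le1.1 .
\]
Thus $V$ takes no values in $(\frac{11}9,2]$ on $\G\cap\overline B_\delta$. As $V$ is continuous and $V(0)=1$, we have $0.8\le V\le\frac{11}9$ within intrinsic distance $\delta$ of the origin.\qed

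\section{Analytic continuation: Proof of Theorem~\ref{thm:analytic}}\label{sec:analytic}

For $\xi,\eta\in\C^n$ we write $\xi\cdot\eta=\sum\xi_k\eta_k$ and $\xi^2=\xi\cdot\xi$, while $|\xi|$ is the Hermitian norm. For a stationary knot let $\rho(s)$ be the radius of the largest disc around $s\in\R$ to which $\g$ extends holomorphically with $|\g'|\le2$. It is positive by (F3), finite by Liouville's theorem, and $1$-Lipschitz in $s$.

\subsection{Blow-up}

Suppose the theorem fails. Then there are stationary knots $\g_j$ in $\R^{n_j}$ which satisfy \eqref{eq:hyp} with $r=1$ and have $\rho_j(0)\to0$. Let $s_j$ maximize $(1-|s|)/\rho_j(s)$ on $[-1,1]$, and put
\[
 r_j:=\rho_j(s_j),\qquad R_j:=\frac{1-|s_j|}{2r_j}\ge\frac1{2\rho_j(0)}\longrightarrow\infty .
\]
We replace $\g_j$ by $(\g_j(s_j+r_j\,\cdot)-\g_j(s_j))/r_j$ and drop the index $j$. All terms $o(1)$ refer to $j\to\infty$. The new curves satisfy \eqref{eq:hyp} with $r=R$, and
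\[
 \g(0)=0,\qquad\rho(0)=1,\qquad\rho\ge\tfrac12\ \text{ on }[-R,R].
\]
Put $\ee:=\g'(0)$ and $\ell:=\sqrt R$, and let $\G_\ell$ be the part of $\G$ outside $\g((-\ell,\ell))$. Lemma~\ref{lem:flat} gives
\begin{equation}\label{eq:flat}
 \sup_{[-\ell,\ell]}|\g'-\ee|=o(1),\qquad\dist(0,\G_\ell)\to\infty,\qquad\int_{\G_\ell}\frac{ds}{|y|^2}=o(1).
\end{equation}

The function $\log|\g'-\ee|$ is subharmonic and at most $\log3$ on $\{|\Re z|<6,\ |\Im z|<\frac12\}$. It tends to $-\infty$ uniformly on the real segment. By the two-constants theorem and Cauchy's estimates, $W:=(\g,\g',\g'')$ and $W_0(z):=(z\ee,\ee,0)$ satisfy
\begin{equation}\label{eq:close}
 |W-W_0|=o(1)\qquad\text{uniformly on }\Omega:=\{|\Re z|<3,\ |\Im z|<\tfrac13\}.
\end{equation}
Consequently, for $z\in\Omega$,
\begin{equation}\label{eq:nonzero}
\begin{aligned}
 (\g(t)-\g(z))^2&=(t-z)^2(1+o(1))&&\text{for }t\in[-\ell,\ell],\\
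 (y-\g(z))^2&=|y|^2(1+o(1))&&\text{for }y\in\G_\ell .
\end{aligned}
\end{equation}

\subsection{An ordinary differential equation}

If $(y-\xi)^2\ne0$ for all $y\in\G$, we define
\[
 F(\xi,\eta,\zeta):=\int_\G\left(2\,\frac{(y-\xi)-((y-\xi)\cdot\eta)\,\eta}{(y-\xi)^2}-\zeta\right)\frac{ds(y)}{(y-\xi)^2}.
\]
This function is holomorphic where it is defined.

\begin{lemma}[Complexified Euler--Lagrange equation]
For large $j$ we have, on $\Omega\cap\{\Im z>0\}$,
\begin{equation}\label{eq:ode}
 \g'''=-(\g'')^2\g'+\frac3{i\pi}\,F(\g,\g',\g'').
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:nonzero}, $F(W(z))$ is holomorphic there. Denote its integrand at $y=\g(t)$ by $g(t,z)$, and let $\nu:=\g'''+(\g'')^2\g'$. The identity $(\g')^2=1$ persists for complex $z$. With $w=t-z$, Taylor's formula therefore gives
\[
 (\Delta\g)^2=w^2+O(w^4),\qquad \Delta\g-(\Delta\g\cdot\g'(z))\g'(z)=\tfrac12w^2\g''(z)+\tfrac16w^3\nu(z)+O(w^4).
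\]
Hence $g(t,z)-\nu(z)/(3(t-z))$ is holomorphic in both variables near the diagonal. As $z$ tends to $s\in(-3,3)$ from above, Plemelj's formula and \eqref{eq:EL} show that
\[
 F(W(z))\longrightarrow\pv\int g(t,s)\,dt+\frac{i\pi}3\nu(s)=\frac{i\pi}3\nu(s).
\]
So the holomorphic function $F(W)-\frac{i\pi}3\nu$ has boundary values zero on a segment, and it vanishes identically.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:analytic}}

Let $\Omega':=\{|\Re z|<3,\ \frac14<\Im z<3\}$. If $z\in\Omega'$ and $|\xi-z\ee|\le\frac1{100}$, then \eqref{eq:flat} implies, for large $j$,
\[
 |(\g(t)-\xi)^2|\ge\tfrac12|t-z|^2\quad\text{for }|t|\le\ell,\qquad|(y-\xi)^2|\ge\tfrac12|y|^2\quad\text{for }y\in\G_\ell .
\]
So $F$ is holomorphic and bounded by an absolute constant on the $\frac1{100}$-neighborhood of $W_0(\Omega')$. By Cauchy's estimates its derivative is bounded by an absolute constant on the $\frac1{200}$-neighborhood. At $W_0(z)$ the integrand equals $2(y-\sk{y,\ee}\ee)/((y-z\ee)^2)^2$, and \eqref{eq:flat} gives
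\[
 |F(W_0(z))|\le o(1)\int_\R\frac{|t|}{|t-z|^4}\,dt+o(1)=o(1)\qquad\text{uniformly on }\Omega'.
\]

Regard \eqref{eq:ode} as a first-order system for $W$. We have shown that $W_0$ solves it on $\Omega'$ up to an error $o(1)$. By \eqref{eq:close}, $W-W_0=o(1)$ at $z_0=0.3\,i\in\Omega\cap\Omega'$. Gronwall's inequality along the segments issuing from $z_0$ shows that $W$ continues holomorphically to the convex set $\Omega'$, with $|W-W_0|=o(1)$. By reflection in the real axis, $\g$ extends to $\{|\Re z|<3,\ |\Im z|<3\}$ with $|\g'|\le1+o(1)$. This contradicts $\rho(0)=1$.\qed

\section{Global estimates: Proof of Theorems~\ref{thm:main} and~\ref{thm:compact}}\label{sec:global}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $\G$ is not a round circle. Note that $E\ge4$, so absolute factors can be absorbed into $e^{CE}$.

For $b\in\G$ take $T$ from Theorem~\ref{thm:harnack}, and let $\tilde\g$ be the arc-length parametrization of $T(\G)$ with $\tilde\g(0)=T(b)$. Theorem~\ref{thm:analytic} applies to it with $r=\delta$. By Cauchy's estimates there is an absolute constant $\eta\in(0,\delta/2)$ such that
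\begin{equation}\label{eq:local}
 \tfrac12\le V_{T(\G)}\circ\tilde\g\le2\quad\text{and}\quad|\tilde\g''|\le\frac1{4\eta}\qquad\text{on }[-2\eta,2\eta].
\end{equation}
On this interval every chord is at least half as long as its arc. Since $V\,ds$ is invariant, $T$ maps the two arcs of mass $\eta$ adjacent to $b$ into $\tilde\g([-2\eta,2\eta])$, and their images have lengths in $[\eta/2,2\eta]$.

Choose consecutive points $b_j\in\G$, $j\in\Z$, such that the arc $A_j$ from $b_{j-1}$ to $b_j$ has mass $\eta$. Any $\lceil E/\eta\rceil$ consecutive arcs cover $\G$. Let $T_j$ be the transformation belonging to $b_j$. Up to a similarity, $T_j^{-1}$ is the identity or an inversion $\iota_q$ with $q\notin T_j(\G)$.

\emph{Proof of} (i). The inversion $\iota_q$ turns the unit tangent $\tilde\g'$ into $\tilde\g'-2\sk{\tilde\g',\omega}\omega$, where $\omega=(\tilde\g-q)/|\tilde\g-q|$. The derivative of this vector is bounded by $|\tilde\g''|+4|\omega'|$. By \eqref{eq:local} and Lemma~\ref{lem:radial}, each $A_j$ has total curvature $\lesssim1$. Summing over $j$ proves (i).

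\emph{Proof of} (ii). The function $\phi:=|DT_j^{-1}|^{-1/2}$ is either constant or a multiple of $|\cdot-q|$. By \eqref{eq:covariance},
\[
 V_\G(T_j^{-1}y)=\phi(y)^2\,V_{T_j(\G)}(y).
\]
Let $y':=T_j(b_j)$, $y'':=T_j(b_{j-1})$, and $y\in T_j(A_{j+1})$. Then $|y-y'|\le2\eta\le8|y'-y''|$, so the triangle inequality gives
\[
 \phi(y)\le\phi(y')+8\big(\phi(y')+\phi(y'')\big).
\]
Together with \eqref{eq:local} this yields
\begin{equation}\label{eq:doubling}
 \max_{A_{j+1}}V_\G\le4\cdot17^2\,\max_{A_j}V_\G .
\end{equation}
Inequality \eqref{eq:doubling} holds for every M\"obius image of $\G$, so we may replace $\G$ by $T_0(\G)$. Then $V\le2$ on $A_0$, and iteration gives $V\le e^{CE}$ on all of $\G$. Hence \eqref{eq:hyp} holds around every point with $r=\min(\delta,e^{-CE})$. Theorem~\ref{thm:analytic} provides the holomorphic extension, and Lemma~\ref{lem:flat} the bi-Lipschitz bound. The length of $\G$ lies in $[2\delta,5]$, so scaling it to one only changes $C$.\qed

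\subsection{Proof of Theorem~\ref{thm:compact}}

Normalize the knots as in Theorem~\ref{thm:main}(ii), with $\g_j(0)=0$. By Montel's theorem a subsequence converges with all derivatives to an embedded arc-length parametrized curve $\g$. It is stationary by (F2). This proves (i).

By (F4), $E(\g_j)=E(\g)$ for large $j$. So in each fixed dimension there are only finitely many critical values up to $\Lambda$. A stationary knot contained in an affine subspace is stationary in that subspace. Part (ii) therefore follows from the next lemma.

\begin{lemma}[Bound on the dimension]
A stationary knot normalized as in Theorem~\ref{thm:main}(ii) lies in an affine subspace of dimension at most $e^{CE}$.
\end{lemma}

\begin{proof}
Let $v\in\R^n$, $f:=\sk{\g,v}$, and $w=t-s\in[-\frac12,\frac12]$. With constants bounded by $e^{CE}$, we have
\[
 |\Delta\g|^{-k}=|w|^{-k}+O(|w|^{2-k})\quad(k=2,4),\qquad\sk{\Delta\g,\g'(s)}=w-\tfrac16|\g''(s)|^2w^3+O(w^4).
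\]
For fixed $w$, moreover, $\|\Delta f-wf'\|_{L^2}\le w^2\|f''\|_{L^2}$, and $\|f'\|_{L^2}\le\|f''\|_{L^2}$. Taking the scalar product of \eqref{eq:EL} with $v$, we see that
\[
 Qf(s):=\pv\int_{-1/2}^{1/2}\frac{2\Delta f-2wf'(s)-w^2f''(s)}{w^4}\,dw
\]
satisfies $\|Qf\|_{L^2}\le e^{CE}\|f''\|_{L^2}$. The operator $Q$, which goes back to \cite{He}, is the Fourier multiplier
\[
 |\xi|^3\int_{-|\xi|/2}^{|\xi|/2}\frac{2\cos y-2+y^2}{y^4}\,dy\gtrsim|\xi|^3,\qquad\xi\in2\pi\Z .
\]
Hence $\|f'''\|_{L^2}\le J\|f''\|_{L^2}$ for an integer $J\le e^{CE}$. If the Fourier coefficients $\hat f(1),\dots,\hat f(J)$ vanish, this forces $f$ to be constant. Their vanishing amounts to $2J$ real linear conditions on $v$, so $\G$ lies in an affine subspace of dimension at most $2J$.
\end{proof}

\section{Optimality: Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

We use a symmetry to force a knot to wind many times around the origin. It can do so with energy proportional to the number of turns only if the turns are spread over exponentially many scales.

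\subsection{A symmetric minimization problem}

Let $R_1,R_2,R_3$ be the rotations by $\pi$ about the coordinate axes of $\R^3$. Let $\mathcal S$ be the set of injective curves $\g\in(H^{3/2}\cap H^{1,\infty})(\R/\Z,\R^3)$, with $|\g'|$ bounded away from zero, such that
\[
 \g(-s)=R_1\g(s),\qquad\g(\tfrac12-s)=R_2\g(s).
\]
Then also $\g(s+\frac12)=R_3\g(s)$. By injectivity, $\g$ meets the first axis exactly at $s=0,\frac12$ and the second exactly at $s=\pm\frac14$. It misses the third axis, and in particular the origin.

Project $\g|_{[0,1/4]}$ radially onto the octahedron $\mathcal O=\{|y_1|+|y_2|+|y_3|=1\}$. The result is a Lipschitz path which starts and ends at vertices and meets no vertex in between. Away from its vertices $\mathcal O$ is flat. So we can develop the path into the plane, by rolling $\mathcal O$ on a tiling by triangles congruent to its faces. The development has the same length as the path and joins two vertices of the tiling. Let $D(\g)$ be the distance between these two vertices.

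Suppose that $\g_j\to\g$ uniformly, with all curves in $\mathcal S$ and with bounded Lipschitz constants. The developments over $[\eps,\frac14-\eps]$ converge up to rigid motions, and the remaining pieces have length $O(\eps)$. As $D$ takes values in a discrete set, it follows that
\begin{equation}\label{eq:D}
 D(\g_j)=D(\g)\qquad\text{for large }j .
\end{equation}

\begin{lemma}[Winding stationary knots]\label{lem:existence}
For every large integer $m$ there is a stationary knot $\g\in\mathcal S$ with $D(\g)\ge m$ and $E(\g)\lesssim m$.
\end{lemma}

\begin{proof}
We first construct a competitor. Let $\sigma$ be a unit-speed parametrization of the great circle in the plane $y_1+y_2+y_3=0$, and consider the spiral $e^t\sigma(t)$, $0\le t\le2\pi m$. Prolong it smoothly at its inner end by a fixed arc coming from the first axis. Prolong it at its outer end by a fixed arc, dilated by $e^{2\pi m}$, which goes to the second axis. We choose these arcs so that they meet no axis elsewhere and $|y|$ increases strictly along the whole path. Near the first axis we take a segment perpendicular to it, and near the second axis the image of a perpendicular segment under $\iota_0$. The path and its images under $R_1,R_2,R_3$ then form a smooth embedded curve in $\mathcal S$.

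The spiral projects to $m$ turns of a hexagon through midpoints of edges of $\mathcal O$. This hexagon is a closed geodesic of length $3\sqrt2$, so its development is straight. Hence $D\ge3\sqrt2\,m-C\ge m$. For every point $b$ on the curve, the part in $B_{c|b|}(b)$ is a single arc of curvature $\lesssim1/|b|$, and for every $r$ the length in $B_r$ is $\lesssim r$. The constants do not depend on $m$, by self-similarity. Therefore $V(b)\lesssim1/|b|$, and $E\lesssim1+\int ds/|y|\lesssim m$.

Now take a minimizing sequence for $E$ in $\{\g\in\mathcal S:D(\g)\ge m\}$, scaled to length one and parametrized by arc length. By symmetry the curves have barycenter $0$, and by (F1) they are uniformly bi-Lipschitz. So a subsequence converges uniformly to a symmetric, injective, $1$-Lipschitz curve $\g$. By Fatou's lemma,
\[
 \int_0^1\int_{-1/2}^{1/2}\left(\frac1{|\g(s+w)-\g(s)|^2}-\frac1{w^2}\right)dw\,ds
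\]
is at most the infimum. The inner integral diverges wherever $|\g'(s)|<1$, so $|\g'|=1$ almost everywhere. By (F1) and \eqref{eq:D}, $\g$ belongs to $\mathcal S$ and is a minimizer.

If $h$ is smooth and has the symmetries of $\g$, then $\g+\tau h$ is admissible for small $|\tau|$, by (F2) and \eqref{eq:D}. Thus $\delta E(\g;h)=0$. The linear functional $\delta E(\g;\cdot)$ is invariant under $h\mapsto R_1h(-\,\cdot)$ and $h\mapsto R_2h(\frac12-\cdot)$. Averaging over the group of order four generated by these maps shows that it vanishes for all smooth $h$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:sharp}}

Let $\G=\G_m$ be the knot from Lemma~\ref{lem:existence}, and denote its curvature by $\kappa$. For $U\subset\R^3$ let
\[
 \Theta(U):=\int_{\g^{-1}(U)}\Big|\Big(\frac\g{|\g|}\Big)'\Big|\,ds,\qquad E(U):=\int_{\G\cap U}V\,ds .
\]
Then $\Theta(\R^3)\gtrsim D(\g)\ge m$.

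\emph{Total curvature.} For every unit vector $v$, Rolle's theorem shows that $\sk{\g',v}$ has at least as many zeros as $\sk{\g,v}$. By Crofton's formula, the total curvature is thus at least $\Theta(\R^3)\gtrsim m\gtrsim E$. Theorem~\ref{thm:main}(i) then gives $E\gtrsim m$, so $E(\G_m)\to\infty$.

\emph{Two distant osculating circles.} Let $U\subset\overline B_r$ be a Borel set and $\lambda:=\HH(\G\cap U)/r$. We apply Lemma~\ref{lem:length} with radius $2r$ and integrate over $b\in\G\cap U$. This gives $\lambda^2\le8\lambda+4E(U)$, hence
\begin{equation}\label{eq:lambda}
 \HH(\G\cap U)\le r\big(8+2\sqrt{E(U)}\big).
\end{equation}
Let $\rho\in(0,\infty)$ be the largest number such that $\kappa\le1/\rho$ on $\G\cap B_{2\rho}$. We claim that $\Theta(B_\rho)\lesssim\sqrt E$. If $\G$ meets $B_\rho$, it is longer than $\rho$ by Fenchel's theorem, and we cut it into arcs with lengths in $[\rho/2,\rho]$. Those which meet $B_\rho$ lie in $B_{2\rho}$. By \eqref{eq:lambda} their number is $\lesssim\sqrt E$, and by Lemma~\ref{lem:radial} each contributes $\lesssim1$. This proves the claim.

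By maximality of $\rho$ there is a point of $\G\cap B_{4\rho}$ with $\kappa>1/(2\rho)$. Its osculating circle $S_1$ lies in $B_{8\rho}$.

The inversion $\iota_0$ preserves the energy, the radial projection, and osculating circles. Applying the same argument to $\iota_0(\G)$, we find $R>0$ with $\Theta(\{|y|>R\})\lesssim\sqrt E$ and an osculating circle or line $S_2$ of $\G$ outside $B_{R/8}$.

Since $E\lesssim m$, the shell $\{\rho\le|y|\le R\}$ carries $\Theta\gtrsim m$ for large $m$. Cover it by $J=\lfloor\log_2(R/\rho)\rfloor+1$ disjoint dyadic shells $U_j$. Using $|(\g/|\g|)'|\le1/|\g|$ and \eqref{eq:lambda}, we get
\[
 m\lesssim\sum_{j=1}^J\big(1+\sqrt{E(U_j)}\big)\le J+\sqrt{JE}.
\]
Thus $J\gtrsim m$, that is, $R/\rho\ge e^{cm}$. For all finite points $y_i,y_i'\in S_i$ it follows that
\begin{equation}\label{eq:cross}
 \frac{|y_1-y_1'|\,|y_2-y_2'|}{|y_1-y_2|\,|y_1'-y_2'|}\le64\rho\,\frac{|y_2|+|y_2'|}{|y_2|\,|y_2'|}\lesssim e^{-cm}.
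\end{equation}

\emph{M\"obius images.} Suppose that $T(\G)$ has length one and maximal curvature $k$, so $k\ge2\pi$. Its osculating circles $T(S_i)$ have radius at least $1/k$. Let $y_i$ be the point where $S_i$ osculates $\G$, and choose a finite point $y_i'\in S_i$ with $|T(y_i)-T(y_i')|=1/k$. Then $|T(y_1)-T(y_2)|\le\frac12$ and $|T(y_1')-T(y_2')|\le\frac12+\frac2k<1$. So the cross ratio in \eqref{eq:cross}, which is M\"obius invariant, is at least $k^{-2}$. Hence $k\ge e^{cm}$ for large $m$. As $E\lesssim m$, the proof is complete.\qed

\appendix
\section{Appendix}

We collect three elementary estimates. None of them requires stationarity. In the first two, $\G$ is a smooth embedded closed curve.

\begin{lemma}[Length in a ball]\label{lem:length}
For $b\in\G$ and $r>0$ we have $\HH(\G\cap\overline B_r(b))\le4r+r^2V(b)$.
\end{lemma}

\begin{proof}
Let $\G^*:=\iota_b(\G\setminus\{b\})$. Applying \eqref{eq:mu} between the first and the last point of $\G^*$ in $\overline B_R$, we get $\HH(\G^*\cap\overline B_R)\le2R+V(b)$. Hence
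\[
 \HH(\G\cap\overline B_r(b))=\int_{\G^*\setminus B_{1/r}}\frac{ds}{|y|^2}\le\int_{1/r}^\infty\frac2{R^3}\,(2R+V(b))\,dR=4r+r^2V(b).\qedhere
\]
\end{proof}

\begin{lemma}[Bounded density implies flatness]\label{lem:flat}
Assume \eqref{eq:hyp}. Then
\[
 |\g'(t)-\g'(s)|^2\le40\,|t-s|/r\qquad\text{for }s,t\in[-r,r].
\]
If $0<\ell\le r/160$, the arc $\G_\ell:=\G\setminus\g((-\ell,\ell))$ satisfies
\[
 \int_{\G_\ell}\frac{ds}{|y-\g(0)|^2}\le\frac5\ell,\qquad\dist(\g(0),\G_\ell)\ge\frac\ell5 .
\]
\end{lemma}

\begin{proof}
Let $b=\g(s)$ with $|s|\le r$. Since $\diam\G\ge r$, the curve $\iota_b(\G\setminus\{b\})$ contains a point $z^*$ with $|z^*|\le2/r$. By \eqref{eq:mu}, every point $y^*$ on it satisfies $|y^*-z^*|\le|\sk{y^*-z^*,\g'(s)}|+1/r$, and therefore
\[
 |y^*|-|\sk{y^*,\g'(s)}|\le5/r .
\]
Take $y^*=\iota_b(\g(t))$ with $0<t-s<r/10$. For $\nu:=\Delta\g/|\Delta\g|$ we obtain $1-|\sk{\nu,\g'(s)}|\le5(t-s)/r$. By continuity in $t$ the scalar product is positive, so $|\nu-\g'(s)|^2\le10(t-s)/r$. If also $t\le r$, the same bound holds for $|\nu-\g'(t)|^2$. This gives the first claim, which is trivial for $|t-s|\ge r/10$.

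It follows that $|\g'-\g'(0)|\le\frac12$ on $[-\ell,\ell]$, so $|\g(\pm\ell)-\g(0)|\ge\ell/2$. Thus the end points of $\iota_{\g(0)}(\G_\ell)$ lie in $\overline B_{2/\ell}$. By \eqref{eq:mu} this arc has length at most $4/\ell+1/r\le5/\ell$, and so it is contained in $B_{5/\ell}$. These are the remaining two claims.
\end{proof}

\begin{lemma}[Radial projection]\label{lem:radial}
Let $\alpha:[0,\ell]\to\R^n$ be parametrized by arc length with $|\alpha''|\le1/\ell$, and let $q$ be a point not on $\alpha$. Then $\omega:=(\alpha-q)/|\alpha-q|$ satisfies $\int_0^\ell|\omega'|\le32$.
\end{lemma}

\begin{proof}
Let $\alpha(s_0)$ be a point nearest to $q$, at distance $d$. Every chord of $\alpha$ is at least half as long as its arc, so $|\alpha(s)-q|\ge\max(d,|s-s_0|/4)$. The component of $\alpha(s)-q$ orthogonal to $\alpha'(s)$ has norm at most $d+|s-s_0|^2/\ell$. Hence
\[
 |\omega'(s)|\le\frac d{\max(d,|s-s_0|/4)^2}+\frac{16}\ell ,
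\]
and each of the two terms has integral at most $16$.
\end{proof}

\end{document}
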